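\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Nonlinear Boltzmann equation for a dilute Bose gas with strong repulsion,
up to logarithms of the mean free time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a three-dimensional Bose gas with a fixed repulsive pair potential of arbitrary strength. The initial state
is quasifree, spatially inhomogeneous and may be far from equilibrium. We prove that at low density $\rho$ the Wigner
function follows the nonlinear Boltzmann equation with the exact two-particle cross section, to all orders in the
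collision frequency, up to times $\rho^{-1}|\log\rho|^{-b}$. The mean free time is of order $\rho^{-1}$. On that time
scale itself we prove that every coefficient of the density expansion converges to the corresponding coefficient of
the Boltzmann series. The Hamiltonian contains no noise or small parameter, and nothing is assumed about the state at
positive times. The proof rests on smoothing estimates for cluster operators, on an approximation in norm of the
many-body wave function, and on a comparison of Feynman graphs in dimensions two and three.
\end{abstract}

\section{INTRODUCTION}

A dilute gas obeys a reversible equation for all of its particles, yet in practice it is described by an irreversible
equation for one particle. In quantum theory the second description is expected to emerge in the low density limit. In
this limit the interaction is fixed, the density $\rho$ tends to zero, and time is measured in units of $1/\rho$ (see
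the review of Spohn~\cite{Sp}).

The limit is best understood for a test particle in a medium whose particles do not interact with each other.
D\"umcke~\cite{Du} derived the reduced dynamics of an $N$-level atom in an ideal gas. Accardi and Lu~\cite{AL}
obtained a quantum stochastic equation for the atom and the gas, and Pechen~\cite{Pe} expressed it through the
one-particle $S$ matrix, for a quasifree state of the gas that need not be thermal. The quantum Lorentz gas was treated
by Eng and Erd\H os~\cite{EE}. All these equations are linear.

In a real gas each particle is both a test particle and a part of the reservoir, and one expects the nonlinear
Boltzmann equation. For classical particles this is the theorem of Lanford~\cite{La}, recently extended to long
times~\cite{DHM,DJW}. For quantum particles the closest result known to us is due to Benedetto, Castella, Esposito and
Pulvirenti~\cite{B1}. For a small potential they proved that a subseries of the perturbation expansion converges to the
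Boltzmann solution, leaving open the other terms and the remainder. More is known at weak coupling: term-by-term
convergence~\cite{B2}, a derivation under regularity assumptions on the solution~\cite{CH}, and results near a
condensate or near equilibrium~\cite{CHo,MNST}.

Here we consider a cloud of bosons of diameter $L$ and density $\rho=\kappa/L$. It contains about $N=\kappa L^2$
particles, and $\kappa$ is the ratio of $L$ to the mean free path. The main result (Theorem~\ref{main}) is that the
rescaled Wigner function at time $\tau L$ is described by
\begin{equation}\label{BE}
\partial_\tau f+p\cdot\nabla_Xf=\kappa\,Q(f,f),
\end{equation}
where $Q$ contains the full symmetrized quantum cross section. For $\kappa=(\log L)^{-b}$, with $b$ large enough, the
error is smaller than every power of $\kappa$. The result thus accounts for chains of any finite number of collisions,
in a gas where about $L^2(\log L)^{-2b}$ collisions take place.

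We do not reach fixed $\kappa$, which would be the complete quantum analogue of Lanford's theorem. For fixed $\kappa$
we prove the convergence of each term of the series (Theorem~\ref{terms}), but our estimate of the remainder loses a
power of $\log L$. The wave kinetic equation was also first derived below the kinetic time~\cite{BGHS,CG,DH1}, with a
loss of a small power, and only later at that time~\cite{DH2}. There the interaction is weak. Here it is not, and even
the two-particle Born series may diverge.

The proof has three parts. First, we bound connected diagrams built from the exact $k$-particle evolutions, using the
positive commutator of Lavine~\cite{Lv}. Second, we approximate the wave function by an exponential of the coupled
cluster type~\cite{CK}, truncated at clusters of size about $\log L$. This exponential need not be normalizable. We
localize it by means of the diffusion associated with the Polchinski equation (F\"ollmer's drift, see~\cite{BBD}).
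Third, analytic continuation in the coupling constant reduces the limit of each coefficient to a statement about single
Feynman graphs. A three-dimensional graph is dominated by the cube of a one-dimensional graph. The square of the latter
is a positive two-dimensional graph, to which the first part applies.

The paper is organized as follows. Section~2 describes the model. In section~3 we estimate the diagrams, and in
section~4 we prove that the density expansion represents the true dynamics. Section~5 concerns two-particle scattering.
The coefficients are computed in section~6, and equation~(\ref{BE}) is obtained in section~7. The Appendix contains the
smoothing estimates.

\section{A DILUTE INTERACTING BOSE GAS}

Let ${\cal H}=L^2(\mathbb R^3)$. The Hamiltonian $H$ on the boson Fock space $\Gamma({\cal H})$ acts on $k$ particles as
\[
H_k=\frac12\sum_ip_i^2+\lambda\sum_{i<j}V(x_i-x_j),\qquad U_k(t)=e^{-itH_k}.
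\]
We regard $H_k$ as an operator on the whole of ${\cal H}^{\otimes k}$. The coupling constant is $\lambda=1$ unless
stated otherwise. We assume that $V$ is a radial Schwartz function, nonincreasing in $|x|$, and that for some
$\alpha\in(0,1]$
\begin{equation}\label{V}
\int|\hat V(q)|\,e^{|q|^\alpha}dq<\infty .
\end{equation}
Gaussians and the usual compactly supported bumps, of any height, are examples.

A {\it symbol} is a function $a(X,p)=\int\hat a(\eta,p)e^{i\eta\cdot X}d\eta$ with $\hat a\in C_c^\infty(\mathbb R^6)$.
We write $\Op(a)$ for the Weyl quantization of $a(x/L,p)$. Its kernel in the momentum representation is
$L^3\hat a(L(p-p'),\frac12(p+p'))$. Fix a symbol $g$. The initial state is the gauge invariant quasifree state with
one-particle density matrix
\[
\gamma=\rho\,GG^*,\qquad G=(2\pi)^{3/2}\Op(g),\qquad\rho=\kappa/L .
\]
Its mean particle number is $N\int|g|^2$, where $N=\kappa L^2$. Expectations at time $t$ are denoted by
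$\langle\cdot\rangle_t$. Throughout, $0\le t\le\tau_0L$ with $\tau_0$ arbitrary and fixed.

By the Glauber--Sudarshan representation, the initial state is the average of the coherent states with amplitude
$\zeta=\sqrt\rho\,G\xi$, where $\xi$ is a complex white noise over $\cal H$. Thus
\[
\langle\dG(A)\rangle_t=\E\,e^{-\|\zeta\|^2}\sum_k\frac1{k!}
\Bigl\langle\zeta^{\otimes k},U_k(t)^{-1}\sum_iA_i\,U_k(t)\zeta^{\otimes k}\Bigr\rangle .
\]
Expansion in powers of $\zeta$ gives a formal series $\sum_{n\ge1}\rho^n\Tr A\gamma_n(t)$, the {\it density
expansion}. The coefficient $\gamma_n(t)$ involves only $U_1,\dots,U_n$ and is an entire function of $\lambda$.

Let $\mathfrak f({\bf k},{\bf k}')$ be the scattering amplitude of $-\Delta+V$. For $p,p_*\in\mathbb R^3$ and
$\omega\in S^2$ put ${\bf k}=\frac12(p-p_*)$, ${\bf k}'=|{\bf k}|\omega$ and $p',p_*'=\frac12(p+p_*)\pm{\bf k}'$. The
cross section and the collision operator are
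\begin{gather*}
\sigma=\tfrac12|\mathfrak f({\bf k},{\bf k}')+\mathfrak f(-{\bf k},{\bf k}')|^2,\\
Q(f,h)(p)=\int dp_*\int d\omega\,|p-p_*|\,\sigma\,\bigl(f(p')h(p'_*)-f(p)h(p_*)\bigr).
\end{gather*}
By the optical theorem $|{\bf k}|\int\sigma\,d\omega$ is bounded. Hence $Q$ is bounded in the norm
$\int\sup_pe^{|p|^2}|\hat f(\eta,p)|\,d\eta$, which free transport preserves. For small $\kappa$ the solution
of~(\ref{BE}) on $[0,\tau_0]$ with datum $|g|^2$ is therefore the convergent series
$f^\kappa=\sum_{n\ge1}\kappa^{n-1}f_n$, where $f_1=e^{-\tau p\cdot\nabla}|g|^2$ and
\begin{equation}\label{rec}
f_n(\tau)=\int_0^\tau e^{-(\tau-\tau')p\cdot\nabla}\sum_{n'+n''=n}Q(f_{n'},f_{n''})(\tau')\,d\tau' .
\end{equation}

We use the following conventions. Put $\ell=\log L$ and $K=\lceil20\ell\rceil$. The letter $\Lambda$ stands for a power
of $\ell$ whose exponent depends only on $\alpha$ and may change from line to line. Other constants may depend on $V$,
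$g$ and $\tau_0$, and $L$ is always large. We write $x\simeq y$ if $x-y=O(L^{-j})$ for every $j$.

\section{CLUSTER OPERATORS AND CONNECTED DIAGRAMS}

In this section we bound the connected parts of the evolution (Lemma~\ref{sector}) and the diagrams made of them
(Lemma~\ref{diagram}). No expansion in $V$ is used.

For a finite set $B$ of particles the cluster (Ursell) operators~\cite{KU} are defined by
$U_B=\sum_\pi\bigotimes_{C\in\pi}U^c_C$, where $\pi$ runs over the partitions of $B$. For $|B|\ge2$ they vanish at
$t=0$ and satisfy
\begin{equation}\label{ursell}
i\partial_tU^c_B=H_BU^c_B+\lambda\sum_{\{B_1,B_2\}}\ \sum_{i\in B_1,\,j\in B_2}V_{ij}\,U^c_{B_1}\otimes U^c_{B_2},
\end{equation}
the first sum being over partitions into two classes. Let $A$ be an operator with
\begin{equation}\label{A}
|A(p,p')|\le CL^3\,{\bf 1}(|p-p'|\le C/L),
\end{equation}
and put
\[
T_k=\rho^{k/2}U_k^c(t)G^{\otimes k},\qquad T^A_k=\sum_iA_iT_k .
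\]

Let $z$ be a complex white noise independent of $\xi$. In the Segal--Bargmann representation a symmetric
$\psi\in{\cal H}^{\otimes k}$ is the random variable $\langle z^{\otimes k},\psi\rangle/\sqrt{k!}$. Creation operators
are multiplications, and annihilation is $\partial=\partial/\partial\bar z$. We refer to~\cite{Ja} for this, for Wick's
theorem and for hypercontractivity. As a formal series in $\zeta$, the evolved coherent vector is
\begin{equation}\label{exp}
\Psi_t=e^{-\|\zeta\|^2/2}\exp\sum_{k\ge1}F_k,\qquad F_k=\frac1{k!}\langle z^{\otimes k},T_k\xi^{\otimes k}\rangle .
\end{equation}
The operator $\dG(A)$ multiplies it by $\sum F^A_k$, where $F_k^A$ is defined with $T^A_k$ in place of $T_k$.

We need the following estimates, which are proved in the Appendix. For a pair $e=\{i,j\}$ let
$w_e=\langle x_i-x_j\rangle^{-7/2}$. For a partition $\pi$ of $k$ particles let $H_\pi$ be $H_k$ without the
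interactions between different classes. Consider on $[0,t]$ the equation
\begin{equation}\label{inh}
i\partial_su=H_\pi u+\sum_ew_ej_e+j_0,\qquad u(0)=0,
\end{equation}
and put
\[
\tn u=\sup_s\|u(s)\|+\sum_e\|w_eu\|_{L^2_sL^2},\qquad S=\sum_e\|j_e\|_{L^2_sL^2}+\|j_0\|_{L^1_sL^2}.
\]

\begin{lemma}\label{smooth}
{\rm(i)} For each $k$ one has $\tn u\le C_kS$ for all $\lambda$ in a complex neighborhood of $[0,1]$ that does not
depend on $L$.

{\rm(ii)} If $P\ge1$ and $\delta=\sup_s\|{\bf 1}(|p|>P)\,p\,u(s)\|$, where $p\in\mathbb R^{3k}$, then
$\tn u\le(CkP)^{C_0}(S+\sqrt L\,\delta)$ with an absolute constant $C_0$.

{\rm(iii)} There is $P\le\Lambda$ such that
$\|{\bf 1}(|p|>P)\,p\,e^{-isH_\pi}\varphi\|\le\Lambda2^{-K^2}\|\varphi\|$ for all $s$, all $k\le K$ and all $\varphi$
supported in $\max_i|p_i|\le C$.
\end{lemma}

The variables of the kernel $T_k(p_1,\dots,p_k;r_1,\dots,r_k)$ will be called {\it legs}. The outgoing legs carry the
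momenta $p_i$ and the incoming legs the momenta $-r_i$. On the support of $T_k$ and of $T^A_k$ the total momentum of
all legs lies in a ball of radius $Ck/L$.

\begin{definition}
Take $m\ge0$ disjoint nonempty sets of legs that together do not contain all the legs. Require the total momentum of
each set to lie in a given ball, the sum of the radii being at most $R/L$. The corresponding projection $\Pi$ is called
a condition of order $m$ and width $R$.
\end{definition}

The next two lemmas hold in two cases, with different values of a constant $M$:
\begin{itemize}
\item[(a)] $k\le K$, $R\le\Lambda$, $\lambda=1$, and $M=\Lambda$;
\item[(b)] $k$ and $R$ are bounded, $\lambda$ is in a complex neighborhood of $[0,1]$, and $M$ does not depend on $L$.
\end{itemize}
With a later application in mind we write $d=3$ for the dimension and $\eps=L^{-(d-1)/2}$.

\begin{lemma}\label{sector}
If $\Pi$ has order $m$ and width $R$, then $\|\Pi T_k\|_{\rm HS}\le M^k\kappa^{k/2}\eps^{m-1}$. The same holds for
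$T^A_k$.
\end{lemma}
{\bf Proof.} The operator $A$ is bounded and changes momenta by at most $C/L$, so it suffices to treat $T_k$. Divide
the space of incoming momenta into cubes of side $1/L$. At most $CL^d$ cubes contribute. The restriction of $G(p,r)$ to
one of them is an $L^2(dr)$-valued function $\varphi(p)$ of bounded norm, supported in a ball of radius $C/L$. Fix a
cube for each particle, normalize these functions, and put $u_B(s)=U^c_B(s)\bigotimes_{i\in B}\varphi_i$.

Let $\Pi$ now be a condition of order $m$ and width $R'=R+Ck$ formed from sets of particles that do not cover $B$. We
claim that for $|B|\ge2$
\begin{equation}\label{claim}
\tn{\Pi u_B}\le|B|!\,(M_1\eps)^{|B|-1+m},
\end{equation}
where $M_1$ is a constant of the same kind as $M$. For $|B|=1$ we have $m=0$ and $\|u_B\|=1$. The proof is by induction
on $|B|$, and for fixed $B$ on $m$. It uses two observations.

First, if one of the sets of $\Pi$ contains $i$ but not $j$, then
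\begin{equation}\label{key}
\|\Pi V_{ij}^{1/2}\|\le C(R'/L)^{d/2}.
\end{equation}
To see this, keep only that set and fix $x_j$ and the other momenta in the set. What remains is a Hilbert--Schmidt
operator in the variable $i$.

Second, let $\pi$ be the partition of $B$ into the sets of $\Pi$ and their complement $J_0$. Suppose that
$B=B_1\sqcup B_2$ and that $i\in B_1$ and $j\in B_2$ lie in the same class of $\pi$. Then the induction hypothesis gives
\begin{equation}\label{merge}
\|V_{ij}^{1/2}\Pi(u_{B_1}\otimes u_{B_2})\|_{L^2_sL^2}\le Ck^{d/2}\eps\,|B_1|!\,|B_2|!\,(M_1\eps)^{|B|-2+m}.
\end{equation}
Indeed, the total momentum of $B_1$ lies in a ball of radius $Ck/L$. So~(\ref{key}) and the time integration give the
factor $Ck^{d/2}\eps$. We may assume that $J_0$ meets $B_1$. For fixed momenta of $B_2$, the sets of $\Pi$ that meet
$B_1$ impose a condition on $u_{B_1}$. The other sets lie in $B_2$ and do not contain $j$, so they impose a condition on
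$u_{B_2}$. The orders of these two conditions add up to $m$, and~(\ref{merge}) follows.

Since $\Pi$ commutes with $H_\pi$, equation~(\ref{ursell}) shows that $\Pi u_B$ solves~(\ref{inh}). There are two kinds
of sources. If $i,j$ lie in one class of $\pi$, the source $V_{ij}\Pi(u_{B_1}\otimes u_{B_2})$ has the form $w_ej_e$,
and $j_e$ is bounded by~(\ref{merge}). If they lie in different classes, the source is $\Pi V_{ij}u$ with $u=u_B$ or
$u=u_{B_1}\otimes u_{B_2}$. In this case merge the two classes: add their balls, or drop the ball if one of the classes
is $J_0$. This gives a condition $\Pi'\ge\Pi$ of order $m-1$ and width $R'$ that commutes with $V_{ij}$.
By~(\ref{key}),
\[
\|\Pi V_{ij}u\|_{L^1_sL^2}\le CR'^{d/2}\eps\,\|V_{ij}^{1/2}\Pi'u\|_{L^2_sL^2}.
\]
The last norm is bounded by the induction hypothesis or by~(\ref{merge}). As $\sum|B_1|!\,|B_2|!\le k\,|B|!$, the total
source norm $S$ is at most $C(kR')^6/M_1$ times the right side of~(\ref{claim}).

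In case (b) the claim now follows from Lemma~\ref{smooth}(i). In case (a) we use part (ii). By M\"obius inversion
$U^c_B$ is a combination of the operators $e^{-isH_{\pi'}}$ with total weight at most $k^{2k}$. Part (iii) therefore
gives $\sqrt L\,\delta\le\eps^{2k}$, which is harmless. This proves~(\ref{claim}).

Return to a condition on $T_k$. If its sets contain all outgoing legs, replace one set that has an outgoing leg by the
set of unused legs. By conservation the total momentum of the latter lies in a ball of radius $R'/L$. So we may assume
that some outgoing leg is unused. Let $m_0$ of the sets consist of incoming legs only. They reduce the number of choices
of cubes to $M^kL^{dk}\eps^{2m_0}$. For each choice the other $m-m_0$ sets are covered by~(\ref{claim}). Different
choices are orthogonal and $\rho L^d\eps^2=\kappa$, so the lemma follows. \hfill$\square$

\medskip
A {\it closed diagram} has vertices $T_k$ or $T^A_k$ and vertices given by their complex conjugates. For complex
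$\lambda$ the latter are taken at $\bar\lambda$ before conjugation. Every leg is joined to a leg of the same kind,
outgoing or incoming, on a vertex of the opposite type, and all momenta are integrated. The {\it degree} of the diagram
is the sum of the numbers $k$ over its vertices.

\begin{lemma}\label{diagram}
A connected closed diagram of degree $n$ is bounded by $M^n\kappa^{n/2}\eps^{-2}$.
\end{lemma}
{\bf Proof.} Order the vertices $1,\dots,\nu$ so that each $v<\nu$ has a later neighbor, and let $v^+$ be its latest
neighbor. Denote the kernel at $v$ by $T_v$. Let $\mu_v$ be $|T_v|^2$ integrated over the lines that lead to later
vertices. By the Schwarz inequality the squared modulus of the diagram is at most
\[
\int\prod_v\frac{|T_v|^2}{\mu_v}\ \times\ \int{\bf 1}_{\rm cons}\prod_v\mu_v .
\]
Here ${\bf 1}_{\rm cons}$ imposes the approximate conservation of momentum at every vertex. Integrating the first factor
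from the last vertex backwards shows that it is at most one.

In the second factor each line occurs only in the function $\mu$ of its later end. We again integrate backwards.
Conservation at $v$ prescribes the total momentum of the lines between $v$ and $v^+$ in terms of lines that end before
$v^+$. Hence the integration of $\mu_w$ is subject to a condition on $T_w$ with one set for each $v$ such that $v^+=w$.
For $w<\nu$ these sets miss the legs leading to later vertices. For $w=\nu$ we discard one set. The orders of all the
conditions add up to $\nu-2$, and Lemma~\ref{sector} gives the result. \hfill$\square$

\medskip
By~(\ref{exp}) and Wick's theorem, $\rho^n\Tr A\gamma_n$ is a sum of connected closed diagrams of degree $2n$ with one
vertex $T^A_k$. The total weight of this sum is at most $(Cn)^{Cn}$. Therefore
\begin{equation}\label{apriori}
|\Tr A\gamma_n(t)|\le M^nL^{n+2}.
\end{equation}
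This holds with $M=\Lambda$ for $2n\le K$. For fixed $n$ it holds with $M$ independent of $L$, for all $\lambda$ near
$[0,1]$.

\section{VALIDITY OF THE DENSITY EXPANSION}

A bound on finitely many coefficients does not by itself control the remainder of a series. The next theorem connects
the density expansion with the true dynamics.

\begin{theorem}\label{density}
There is $b=b(\alpha)$ with the following property. Let $L^{-2}\le\kappa\le\ell^{-b}$ and let $A=A^*$
satisfy~(\ref{A}). Then
\[
\langle\dG(A)\rangle_t\simeq\sum_{n\le K/2}\rho^n\Tr A\gamma_n(t),
\]
and the variance of $\dG(A)$ at time $t$ is at most $\Lambda N$.
\end{theorem}
{\bf Proof.} Put $F=\sum_{k\le K}F_k$, $F^A=\sum_{k\le K}F_k^A$ and $\theta=\ell^{b/4}\sqrt\kappa$. Then
$L^{-1}\le\theta\le\ell^{-b/4}$. Until the last line of the proof the exponents in $\Lambda$ do not depend on $b$, and
$b$ is chosen large in comparison with them.

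{\it Step 1: random diagrams.} Let $W_y$, $0\le y\le1$, be a cylindrical complex Brownian motion, independent of $\xi$,
with $W_1=z$. A {\it random diagram} $Y$ has vertices $T_k$ and $\bar T_k$ with $k\le K$, one of which may be replaced
by $T^A_k$. All incoming legs are contracted with $\xi$ or $\bar\xi$. Each outgoing leg is either joined to an outgoing
leg of a vertex of the opposite type, or contracted with $W_y$ as in~(\ref{exp}) (a {\it free} leg), or left {\it open}.
The joined legs must make the diagram connected. Thus $Y(y)$ is a process with values in a Hilbert space. Denote its
degree by $|Y|$. There are at most $\Lambda^n$ random diagrams of degree $n\le5K^2$.

Each vertex is a martingale in $y$, so It\^o's formula reads
\[
dY=\nabla Y\cdot dW+\tfrac12\Delta Y\,dy .
\]
Here the real gradient $\nabla$ opens a free leg, and $\Delta$ joins two free legs of opposite types, in all possible
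ways.

Define $\phi_n(y)$ by the identity of formal power series in $x$
\[
\exp\sum_nx^n\phi_n(y)=\E\Bigl[\exp\sum_kx^k(F_k+\bar F_k)\,\Big|\,\xi,W_y\Bigr].
\]
Let $\phi^A_n$ be the first variation of $\phi_n$ when $F_k$ is changed in the direction $F^A_k$ and $\bar F_k$ is kept
fixed. By Wick's theorem, for $n\le K$ both are combinations of random diagrams of degree $n$ with total weight at most
$\Lambda^n$. Let $\phi$ and $\phi^A$ be their sums over $n\le K$. Unitarity and the definition of $\gamma_n$ give
\begin{equation}\label{ends}
\begin{gathered}
\phi(1)=F+\bar F,\qquad\phi(0)=\|\zeta\|^2,\\
\phi^A(1)=F^A,\qquad c_A:=\E\phi^A(0)=\sum_{n\le K/2}\rho^n\Tr A\gamma_n .
\end{gathered}
\end{equation}
The conditional expectation is a martingale. Comparing powers of $x$ we find
\begin{align}
d\phi&=\nabla\phi\cdot dW-\tfrac12|\nabla\phi|^2dy+\tfrac12{\sum}'\,\nabla\phi_m\cdot\nabla\phi_n\,dy,\label{dphi}\\
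d\phi^A&=\nabla\phi^A\cdot(dW-\nabla\phi\,dy)+{\sum}'\,\nabla\phi_m\cdot\nabla\phi^A_n\,dy,\label{dphiA}
\end{align}
where $\sum'$ runs over $m,n\le K$ with $m+n>K$.

{\it Step 2: stopping.} Put
\[
Z_y=\int_0^y\sum_{|Y|\le K^2}\Bigl(\frac{\|Y(y')\|}{L^3\theta^{|Y|}}\Bigr)^{2K^3}dy',\qquad
y_*=\sup\{y\le1:Z_y<2\}.
\]
Then for $|Y|\le5K^2$
\begin{equation}\label{cut}
\int_0^{y_*}\|Y\|^2dy\le2L^6(e\theta)^{2|Y|}.
\end{equation}
To prove this, take a rooted spanning tree of $Y$ and cut off a minimal branch of degree at least $K$. A vertex has
degree at most $K$ and at most $K$ neighbors, so this branch has degree at most $K^2$. Repeating, we split $Y$ into at
most $|Y|/K+1$ random diagrams of degree at most $K^2$. The lines between them become open legs. The norm of a
contraction is at most the product of the norms, and $L^{3/K}\le e$. H\"older's inequality now gives~(\ref{cut}).

By~(\ref{cut}), $\int_0^{y_*}|\nabla\phi|^2dy\le L^6$. Also the sums $\sum'$ contribute at most
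$CL^6(\Lambda\theta)^K\simeq0$ up to time $y_*$. Define a probability measure $\tilde{\mathbb P}$ by the density
\[
D=\exp\Bigl(\int_0^{y_*}\nabla\phi\cdot dW-\tfrac12\int_0^{y_*}|\nabla\phi|^2dy\Bigr).
\]
By Girsanov's theorem $\tilde W_y=W_y-\int_0^{y\wedge y_*}\nabla\phi$ is a Brownian motion under $\tilde{\mathbb P}$,
and the law of $\xi$ is unchanged. From~(\ref{ends}) and~(\ref{dphi}),
\begin{equation}\label{D}
|e^F|^2e^{-\|\zeta\|^2}/D\simeq1\quad\hbox{uniformly on }\{Z_1<2\}.
\end{equation}

{\it Step 3: stopping is improbable.} We show that for $|Y|\le K^2$
\begin{equation}\label{mom}
\Bigl\|\sup_{y\le y_*}\|Y(y)\|\Bigr\|_{L^{2K^3}(\tilde{\mathbb P})}\le L^\nu\theta^{|Y|},
\end{equation}
where $\nu=1$ if $Y$ has an open leg and $\nu=2$ otherwise.

The initial value $Y(0)$ vanishes if $Y$ has a free leg. Otherwise $\E\|Y(0)\|^2$ is a sum of $|Y|!$ closed diagrams of
degree $2|Y|$, each with at most $\nu$ components. By Lemma~\ref{diagram} and hypercontractivity, the $L^{2K^3}$ norm
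of $Y(0)$ is at most $L^\nu(\Lambda\sqrt\kappa)^{|Y|}$ whenever $|Y|\le5K^2$. For $y\le y_*$,
\[
Y(y)=Y(0)+\int_0^y\nabla Y\cdot d\tilde W+\int_0^y\bigl(\tfrac12\Delta Y+\nabla\phi\cdot\nabla Y\bigr)dy' .
\]
The integrands are sums of random diagrams. By the Burkholder inequality, whose constant here is at most $\Lambda$, the
integrals are controlled by the $L^{2K^3}(\tilde{\mathbb P};L^2(0,y_*))$ norms of these diagrams. If the degree of such
a diagram exceeds $4K^2$, we use~(\ref{cut}). Otherwise we bound its norm by the supremum and expand it again.

Each step uses up a free leg, and open legs stay open. A diagram of degree $n$ is thus reached in at most $n$ steps, and
all such diagrams together have weight at most $\Lambda^n$. So the left side of~(\ref{mom}) is at most
\[
L^\nu\sum_{n\ge|Y|}(\Lambda\sqrt\kappa)^n+L^3\sum_{n>4K^2}(\Lambda\theta)^n .
\]
This proves~(\ref{mom}) for large $b$. By Markov's inequality,
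\begin{equation}\label{exit}
\tilde{\mathbb P}(Z_{y_*}\ge1)\le\Lambda^{K^2}L^{-2K^3}\le L^{-K^3}.
\end{equation}

{\it Step 4: the cutoff.} Let $\chi=\chi_0(Z_1)$, where $0\le\chi_0\le1$ is smooth, equals $1$ on $[0,1]$ and vanishes
beyond $3/2$. Put
\[
\Psi'_t=\chi\,e^{F-\|\zeta\|^2/2}.
\]
By~(\ref{D}) and~(\ref{exit}), $\Psi'_t$ has all moments and $\E|\Psi_t'|^2\simeq1$. We extend $\partial$ to functions
of the path by keeping the bridge $W_y-yz$ fixed.

We claim that all terms containing $\partial\chi$, $\partial^2\chi$ or $\partial_t\chi$ can be neglected. These
derivatives are supported in $\{1\le Z_1<2\}$. There they are bounded by $L^{CK^2}$ times at most two factors
$\|Y'\|_{L^{2K^3}(0,1)}$, summed over the first and second derivatives $Y'$ of the diagrams in $Z_1$. Each $Y'$ is a
polynomial in $(W,\xi)$ of degree at most $2K^2$. Its $L^2$ norm is at most $L^{CK^2}$, because the Hilbert--Schmidt
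norms of $T_k$, $H_kT_k$ and $\partial_tT_k$ are at most $L^{Ck}$. Moreover $\E D^{1+L^{-6}}\le C$. H\"older's
inequality and hypercontractivity then bound $Y'$ by $L^{CK^2}$ in $L^{2K^3}(\tilde{\mathbb P})$. The same argument
applies to the derivatives of $F$. By~(\ref{exit}), a derivative of $\chi$ multiplied by $e^{F-\|\zeta\|^2/2}$ and by at
most two derivatives of $F$ has $L^2$ norm at most $L^{CK^2-K^3/4}\simeq0$. This proves the claim.

Let $\Phi$ be a Segal--Bargmann function such that $\Phi$, $(1+p^2)\partial\Phi$ and $\partial^2\Phi$ have $L^2$ norms
at most $L^C$. Conservation of energy and particle number shows that $\Psi_t$ is of this kind. For the interaction
$\cal V$, Gaussian integration by parts gives
\begin{align*}
\E_W\,\overline{{\cal V}\Phi}\,\chi e^F&=\tfrac12\E_W\langle\partial^2\Phi,V\partial^2(\chi e^F)\rangle,\\
\E_W\,\bar\Phi\chi\,{\cal V}e^F&=\tfrac12\E_W\langle\partial^2(\chi\Phi),V\partial^2e^F\rangle .
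\end{align*}
Here ${\cal V}e^F$ is understood as a polynomial times $e^F$. The right sides differ only by derivatives of $\chi$.
One-particle operators are treated in the same way. Hence
\begin{equation}\label{ibp}
\E\,\overline{O\Phi}\,\Psi'_t\simeq\E\,\bar\Phi\,\chi\,Oe^{F-\|\zeta\|^2/2}\qquad\hbox{for }O=H,\ \dG(A).
\end{equation}
For $O=\dG(A)$ only the bounds on $\Phi$ and $\partial\Phi$ are needed.

{\it Step 5: conclusion.} The series~(\ref{exp}) solves the Schr\"odinger equation degree by degree. So
$(H-i\partial_t)e^F$ is obtained by applying two creation operators to $\frac12V{\cal R}e^F$, where
${\cal R}=\sum'\partial F_m\otimes\partial F_n$. By~(\ref{ibp}), one more integration by parts, and~(\ref{mom}),
\[
i\frac d{dt}\E\,\bar\Psi_t\Psi'_t\simeq-\tfrac12\E\,\langle\partial^2\Psi_t,V{\cal R}\rangle\Psi'_t\simeq0 .
\]
At $t=0$ we have $\Psi'_0=\chi\Psi_0$, and the overlap is $\simeq1$. Therefore
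\begin{equation}\label{norm}
\E|\Psi_t-\Psi'_t|^2\simeq0 .
\end{equation}
Using~(\ref{norm}), (\ref{ibp}), (\ref{D}), (\ref{exit}) and then~(\ref{dphiA}), we obtain
\[
\langle\dG(A)\rangle_t\simeq\E\,F^A|\Psi'_t|^2\simeq\tilde\E\,\phi^A(y_*)\simeq c_A .
\]

For the variance take $\Phi=(\dG(A)-c_A)\Psi_t$ in~(\ref{ibp}). Up to an error $\simeq0$ this gives
\[
\E|\Phi|^2\le C\,\tilde\E|\phi^A(y_*)-c_A|^2\simeq C\,\E|\phi^A(0)-c_A|^2+C\,\tilde\E\int_0^{y_*}|\nabla\phi^A|^2dy .
\]
The first term on the right is a sum of connected closed diagrams. In the second term every diagram has an open leg. By
Lemma~\ref{diagram} and~(\ref{mom}) both are at most $\Lambda L^2\theta^2\le\Lambda N$. \hfill$\square$

\begin{remark}
Formula~(\ref{norm}) approximates the wave function of the whole gas, with an error smaller than every power of the
density. It contains all recollisions and multiple collisions inside clusters of at most $K$ particles.
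\end{remark}

\section{TWO-PARTICLE SCATTERING}

In this section we compute the effect of one collision on a macroscopic observable. Here and in section~6 we allow
$\hat a$ to be any Schwartz function supported in a fixed bounded set of $\eta$. We write $\|a\|$ for a Schwartz norm of
$\hat a$ of sufficiently high order.

Let $A=\Op(a)$ and $A_s=\Op(a_s)$, where $a_s(X,p)=a(X+(t-s)p/L,p)$. Then
\begin{equation}\label{heis}
\frac d{ds}\langle\dG(A_s)\rangle_s=\Bigl\langle\sum_{i<j}(C_s)_{ij}\Bigr\rangle_s,\qquad
C_s=i\lambda[V_{12},A_s\otimes1+1\otimes A_s].
\end{equation}
Put $r_0=e^{\sqrt\ell}$. For $r\in[r_0,2r_0]$ let $s'=\max(s-r,0)$ and
\[
B=U_2(s-s')^{-1}C_sU_2(s-s')P_+ ,
\]
where $P_+$ is the projection onto symmetric functions.

\begin{lemma}\label{two}
For $\lambda$ in a complex neighborhood of $[0,1]$ the momentum kernel of $B$ is bounded by $C\|a\|L^3$. Let
$\lambda=1$, $s\ge2r_0$, and let $\eta,\eta_*$ be bounded. Then the kernel between
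$(p,p_*)+(\eta,\eta_*)/2L$ and $(p,p_*)-(\eta,\eta_*)/2L$ equals
\[
L^3\bigl[\beta_s(\eta+\eta_*,p,p_*)+O\bigl(\|a\|(1+|p|+|p_*|)r_0^{-1/2}\bigr)\bigr],
\]
where
\[
\beta_s(\eta,p,p_*)=\frac{|p-p_*|}{2(2\pi)^3}\int\sigma\,
\bigl[\hat a_s(\eta,p')+\hat a_s(\eta,p_*')-\hat a_s(\eta,p)-\hat a_s(\eta,p_*)\bigr]d\omega .
\]
The function $\beta_s$ is bounded and locally H\"older continuous of order $1/2$, with constant
$C\|a\|(1+|p|+|p_*|)^{1/2}$.
\end{lemma}
{\bf Proof.} Let $h=-\Delta+\lambda V$ be the Hamiltonian of the relative motion. For $\lambda\ge0$ it has no
eigenvalues and no zero energy resonance. The theorem of Jensen and Kato~\cite{JK} then gives
\[
\|\langle x\rangle^{-4}e^{-ish}\langle x\rangle^{-4}\|\le C\langle s\rangle^{-3/2}.
\]
By the Dyson series around a real value of $\lambda$, the integral of this norm over $s>0$ stays bounded in a complex
neighborhood of $[0,1]$. Hence the functions
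\[
\psi^r_{\bf k}=e^{i{\bf k}\cdot x}-i\lambda\int_0^re^{-is(h-{\bf k}^2)}Ve^{i{\bf k}\cdot x}ds
\]
are uniformly bounded in $\langle x\rangle^4L^2$. For $\lambda=1$ they converge there, at the rate $r^{-1/2}$, to the
scattering solutions $\psi_{\bf k}$. The same formula shows that $\psi_{\bf k}$ has the stated H\"older continuity.

Fix the total momenta before and after the action of $B$. Let $P$ be their mean and $\eta/L$ their difference. Then
$A_s\otimes1+1\otimes A_s$ acts on the relative variable as
\[
L^3\sum_\pm e^{\pm i\eta\cdot x/4L}\,\hat a_s(\eta,\tfrac12P\mp i\nabla)\,e^{\pm i\eta\cdot x/4L}.
\]
This operator preserves all polynomially weighted $L^2$ spaces. The kernel of $B$ is $(2\pi)^{-3}$ times the matrix
element of its commutator with $i\lambda V$ between symmetrized functions $\psi^{s-s'}$, multiplied by a free phase. This
proves the bound. For the momenta in the statement the phase is $1+O(r_0(1+|p|+|p_*|)/L)$. So the asymptotic formula
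holds with
\[
\beta_s=(2\pi)^{-3}\langle\psi,i[V,c(-i\nabla)]\psi\rangle,\qquad\psi=\tfrac12(\psi_{\bf k}+\psi_{-{\bf k}}),\qquad
c(q)=\sum_\pm\hat a_s(\eta,\tfrac12P\pm q).
\]

To evaluate this we may take $c$ real, and we may subtract the constant $c({\bf k})$. The Lippmann--Schwinger equation
$\psi=\cos{\bf k}\cdot x-(-\Delta-{\bf k}^2-i0)^{-1}V\psi$ then gives
\[
\langle\psi,i[V,c]\psi\rangle=\int\frac{dq}{(2\pi)^2}\,\delta(q^2-{\bf k}^2)\,(c(q)-c({\bf k}))
\Bigl|\int e^{-iq\cdot x}V\psi\,dx\Bigr|^2 .
\]
On the energy shell the squared modulus equals $8\pi^2\sigma$. The right side is therefore
$|{\bf k}|\int\sigma\,(c({\bf k}')-c({\bf k}))\,d\omega$. \hfill$\square$

\section{THE LIMIT OF THE COEFFICIENTS}

Let $n$ be fixed; in this section constants may depend on it. We call a quantity {\it negligible} if it is
$O(\exp(-c\ell^{1/3}))$ for some $c>0$, uniformly in $t$. The following lemma expresses molecular chaos. Shortly before
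a collision the state may be replaced by the quasifree state with the same one-particle density matrix.

\begin{lemma}\label{chaos}
For $n\ge2$ the difference
\[
\Tr A\gamma_n(t)-\frac1{r_0}\int_{r_0}^{2r_0}dr\int_0^tds\sum_{n'+n''=n}
\Tr B\,\bigl(\gamma_{n'}(s')\otimes\gamma_{n''}(s')\bigr)
\]
is $L^{n+2}\|a\|$ times a negligible quantity.
\end{lemma}
{\bf Proof.} We may assume $\|a\|=1$.

{\it Step 1: continuation in $\lambda$.} The kernel $\gamma_n(p,p')$ vanishes for $|p-p'|>C/L$. So by duality
(\ref{apriori}) gives
\begin{equation}\label{L1}
\int|\gamma_n(p,p')|\,dp\,dp'\le CL^{n-1}.
\end{equation}
Let $E(\lambda)$ be the difference in the lemma divided by $L^{n+2}$. It is an entire function. By~(\ref{L1}) and
Lemma~\ref{two} it is bounded in a neighborhood of $[0,1]$, uniformly in $L$. In particular its Taylor coefficients at
zero satisfy $|E_m|\le C^m$. We shall prove
\begin{equation}\label{Em}
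|E_m|\le r_0^{-1/4}\qquad\hbox{for }m\le\ell^{1/3}.
\end{equation}
It follows that $E$ is negligible on a small fixed disc. By the two-constants theorem it is then negligible at
$\lambda=1$.

{\it Step 2: graphs.} Integrate~(\ref{heis}) and expand the evolution between $s'$ and $s$ in multiple commutators. This
gives $\nu$-particle operators, $\nu\ge2$, to be averaged in the state at time $s'$. Suppose first that this state is
replaced by the quasifree functional with density matrix $\sum\rho^j\gamma_j(s')$. The terms with $\nu=2$ then give
exactly the expression subtracted in the lemma.

In a term with $\nu\ge3$ the potentials connect all $\nu$ particles. Since $\hat V\in L^1\cap L^\infty$, its momentum
kernel is at most $(Cr_0)^mL^3$. By~(\ref{L1}) and Cauchy's estimate these terms contribute to $E_m$ at most
$(Cr_0)^mL^{2-\nu}\le L^{-1/2}$.

It remains to estimate the error of the replacement. Expand the state at time $s'$ by the Dyson series and Wick's
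theorem. After the cancellation of vacuum components, the coefficient of $\rho^n\lambda^m$ is a sum of at most $C^m$
connected Feynman graphs. Up to bounded factors they are time integrals of
\[
I=\Tr\bigl[V_{e'_1}(t'_1)\cdots V_{e'_j}(t'_j)\,A_1(t)\,V_{e_{m-j}}(t_{m-j})\cdots V_{e_1}(t_1)\,
G^{\otimes n}\varsigma\,G^{*\otimes n}\bigr].
\]
Here $\varsigma$ is a permutation, the time dependence is the free one, each of the two sequences of times increases,
and the largest time is $s$. The vertices of the graph are the factors $V$, $A$, $G$ and $G^*$; the last two carry time
zero. Lines are directed along the operator product. Every vertex has as many incoming as outgoing lines.

Call a vertex {\it early} if its time is at most $s'$, and {\it late} otherwise. The late vertices form a connected
subgraph, since they come from multiple commutators. The components of the early subgraph are the graphs of the
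truncated correlation functions at time $s'$. The replacement keeps exactly those graphs in which each early component
is attached to the late subgraph by two lines. We must therefore bound the graphs in which some early component is
attached by at least four lines. Call them {\it correlated}.

{\it Step 3: reduction to one dimension.} A Schwartz function of $x$ is a superposition of the Gaussians
$e^{i\omega\cdot x-|x-x_0|^2}$, with total weight bounded by a Schwartz norm. Apply this to $\hat V$, and to the kernels
of $G$ and $A$ as functions of $(L(p-p'),p')$. Then $I$ becomes a superposition of Gaussian integrals. Real shifts and
linear phases do not increase the modulus of a centered Gaussian integral. Hence
\begin{equation}\label{cube}
|I|\le C^m|I_1|^3 ,
\end{equation}
where $I_1$ is the same graph in dimension one, with $\hat V(q)=e^{-q^2}$ and with the kernel
$L\exp(-L^2(p-p')^2-p'^2)$ for both $G$ and $A$.

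{\it Step 4: a two-dimensional bound.} We claim that the integral over all times, with each sequence ordered, satisfies
\begin{equation}\label{square}
\int|I_1|^2\le\ell^{Cm}L^{n+1}.
\end{equation}
The product $I_1\bar I_1$ is the same graph in dimension $d=2$, for the kinetic energy $\frac12(p_x^2-p_y^2)$ and a
Gaussian potential. The pairs $e_i$ split the particles into connected clusters, and so do the pairs $e_i'$. Since the
integrand is nonnegative, we may drop the time ordering between different clusters. For $\kappa=1$ the integral then
becomes $L^n$ times a connected closed diagram. Its vertices are single terms of the Dyson series of the operators
$T_k$.

The proofs of Lemmas~\ref{sector} and~\ref{diagram} apply to this diagram, with $\eps=L^{-1/2}$ and the following
changes.
\begin{itemize}
\item Cut the Gaussian kernels into pieces on which $L(p-p')$ and $p'$ lie in unit squares. The pieces have summable
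sizes, and the positions of the squares play no role in the proofs.
\item A connected Dyson term solves the free equation with source $V_eu$, where $u$ is a shorter connected term or a
product of two. So we use the free Hamiltonian in place of $H_\pi$, take $w_e=V_e^{1/2}$, and argue by induction on the
number of potentials.
\item Lemma~\ref{smooth} is replaced by $\tn u\le C\ell^2S$. Indeed, the free evolution $U^0$ satisfies
$\|w_eU^0(s)w_e\|\le C\langle s\rangle^{-1}$, whence $\int_0^t\|w_eU^0(s)\varphi\|^2ds\le C\ell\|\varphi\|^2$. This
bounds the Duhamel operator on any rectangle of times by $C\ell$. The triangle of retarded times is the union of a
diagonal strip of width one and $C\ell$ dyadic families of rectangles, each family having disjoint sides.
\end{itemize}
Each potential now costs a factor $C\ell^2$. Thus the diagram is at most $\ell^{Cm}\eps^{-2}=\ell^{Cm}L$, which
is~(\ref{square}).

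{\it Step 5: a pointwise bound.} Up to a factor $C^m$ we have $I_1=L^{2n+1}\int e^{-{\cal M}+i\Omega}$. The integral is
over the momenta $k_l$ of the lines, which are conserved at the vertices $V$. The positive quadratic form $\cal M$ comes
from the Gaussians, and
\[
\Omega=-\tfrac12\sum_l\bigl(t_{{\rm end}(l)}-t_{{\rm start}(l)}\bigr)k_l^2 .
\]
As coordinates take the momenta outside a spanning tree, together with $2n$ of the $2n+1$ momentum differences at $G$,
$G^*$ and $A$. Each $k_l$ is a signed sum of at most $Cm$ arguments of the Gaussians. So
$\int e^{-\cal M}\le(Cm)^{Cm}L^{-2n}$. The oscillation multiplies this by $\prod(1+\omega_j^2)^{-1/4}$, where $\omega_j$
are the eigenvalues of $\Omega$ relative to $\cal M$.

In a correlated graph choose three lines between one early component and the late subgraph. In a spanning tree of the
component let $v$ be the median of their three ends. Define $v'$ in the late subgraph in the same way. Then $v$ and $v'$
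are joined by three paths without common lines. Every cut of the graph is crossed equally often in both directions. A
cut separating $v$ from $v'$ is therefore crossed at least twice in each direction. By Menger's theorem there are two
directed paths $P_1,P_2$ from $v$ to $v'$ without common lines. After their removal, the balance of degrees gives a
directed path $P_3$ from $v'$ to $v$.

Regard these paths as unit flows. The circulations $c=P_1-P_2$ and $c'=P_1+P_3$ are admissible momentum configurations,
with ${\cal M}(c),{\cal M}(c')\le Cm$. They overlap only on $P_1$, along which the time differences telescope. Hence
$|\Omega(c,c')|=\frac12|t_{v'}-t_v|$, and some $|\omega_j|$ is at least $|t_{v'}-t_v|/Cm$. The vertex $v$ has at least
three lines, so it is a vertex $V$, and $t_v\le s-r\le t_{v'}$. We conclude that
\[
|I_1|\le(Cm)^{Cm}L\sum_v\bigl(1+|s-r-t_v|\bigr)^{-1/2}.
\]
The average of the sum over $r\in[r_0,2r_0]$ is at most $Cm\,r_0^{-1/2}$. Together with~(\ref{cube})
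and~(\ref{square}), this shows that the correlated graphs contribute at most $\ell^{Cm}r_0^{-1/2}$ to $E_m$. For
$m\le\ell^{1/3}$ this gives~(\ref{Em}). \hfill$\square$

\begin{theorem}\label{terms}
For every $n\ge1$ there are $C_n,c_n>0$ such that for $0\le\tau\le\tau_0$
\[
\Bigl|L^{-n-2}\Tr\Op(a)\gamma_n(\tau L)-\int a\,f_n(\tau)\,dX\,dp\Bigr|\le C_n\|a\|\exp(-c_n\ell^{1/3}).
\]
For $n=1$ the error is $O(1/L)$.
\end{theorem}
{\bf Proof.} Put
\[
\mu_n(\tau;\eta,p)=L^{-n-2}\gamma_n\Bigl(\tau L;p-\frac\eta{2L},p+\frac\eta{2L}\Bigr),\qquad
\mu_n^\infty(\tau;\eta,p)=\int e^{i\eta\cdot X}f_n(\tau,X,p)\,dX .
\]
The quantity to be estimated is $\int\hat a\,(\mu_n-\mu_n^\infty)\,d\eta\,dp$. Both functions vanish for large $|\eta|$.
Both are bounded in $L^1$, the first by~(\ref{L1}). By Lemma~\ref{smooth}(iii) and duality, the $L^1$ norm of $\mu_n$ on
$|p|>\Lambda$ is $\simeq0$. The function $\mu_n^\infty$ has Gaussian decay in $p$ and is Lipschitz in $\tau$ with values
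in $L^1$.

For $n=1$ the evolution is free, and the claim follows from the kernel of $GG^*$. For $n\ge2$, Lemmas~\ref{chaos}
and~\ref{two} give, up to a negligible error,
\begin{equation}\label{murec}
\int\hat a\,\mu_n(\tau)=\frac1{r_0}\int dr\int_0^{\tau L}\frac{ds}L\sum_{n'+n''=n}
\int\beta_s(\eta+\eta_*,p,p_*)\,\mu_{n'}\Bigl(\frac{s'}L;\eta,p\Bigr)\mu_{n''}\Bigl(\frac{s'}L;\eta_*,p_*\Bigr).
\end{equation}

Let $\delta=\exp(-c\ell^{1/3})$. Cut $\beta_s$ off smoothly at momenta $1/\delta$ and mollify it on the scale
$\delta^2$. The error is negligible, and the Schwartz norms of the result are at most $\delta^{-C}\|a\|$. If $c$ is
small, the induction hypothesis allows us to replace first $\mu_{n'}$ and then $\mu_{n''}$ by their limits. We then undo
the smoothing and replace $s'$ by $s$.

By the convolution theorem the right side of~(\ref{murec}) becomes
\[
\int_0^{\tau L}\frac{ds}L\sum_{n'+n''=n}\frac12\int|p-p_*|\,\sigma\,f_{n'}(p)f_{n''}(p_*)
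\bigl[a_s(p')+a_s(p'_*)-a_s(p)-a_s(p_*)\bigr].
\]
The inner integral is over $X,p,p_*,\omega$, and the functions $f$ are taken at time $s/L$. This is the weak form
of~(\ref{rec}). \hfill$\square$

\section{BOLTZMANN EQUATION FOR THE WIGNER FUNCTION}

We can now combine the two theorems.

\begin{theorem}\label{main}
Let $V$ be a radial nonincreasing Schwartz function satisfying~(\ref{V}). Let $g$ and $a$ be symbols with $a$ real, and
let $\tau_0>0$. Let $f^\kappa$ solve the Boltzmann equation~(\ref{BE}) with datum $|g|^2$. There is $b=b(\alpha)$ such
that for every $n$, all large $L$,
\[
L^{-2}\le\kappa\le(\log L)^{-b}\qquad\hbox{and}\qquad0\le\tau\le\tau_0,
\]
one has
\[
\Bigl|\frac1N\langle\dG(\Op(a))\rangle_{\tau L}-\int a\,f^\kappa(\tau)\,dX\,dp\Bigr|
\le C_n\Bigl(\kappa^n+\kappa\,e^{-c_n(\log L)^{1/3}}+\frac1L\Bigr).
\]
The variance of $N^{-1}\dG(\Op(a))$ is at most $(\log L)^{C}/N$.
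\end{theorem}
{\bf Proof.} Note that $\rho^j/N=\kappa^{j-1}L^{-j-2}$. By Theorem~\ref{density} the normalized expectation is
\[
\simeq\sum_{j\le K/2}\kappa^{j-1}L^{-j-2}\Tr\Op(a)\gamma_j(\tau L).
\]
We may take $b$ so large that $M\le\kappa^{-1/2}$ in~(\ref{apriori}). The terms with $j\ge2n+2$ then add up to
$O(\kappa^n)$. The same is true for the series defining $f^\kappa$. The remaining terms are covered by
Theorem~\ref{terms}. The bound on the variance is part of Theorem~\ref{density}. \hfill$\square$

\begin{remark}
If $\kappa=(\log L)^{-b}$, the error and the fluctuations are $O(\kappa^n)$ for every $n$. The time $\tau L$ is then of
order $\rho^{-1}|\log\rho|^{-b}$. Bose statistics survives only in the symmetrization of $\sigma$, because the
occupation numbers are of order $\rho$.
\end{remark}

\section{CONCLUSIONS}

We have derived the nonlinear Boltzmann equation from the Schr\"odinger equation of a Bose gas with a repulsive
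potential of any strength. The derivation holds to all orders in the collision frequency, for times shorter than the
mean free time by a power of a logarithm. At the mean free time itself, each term of the density expansion has the
Boltzmann limit.

The logarithms are lost in two places. The constant in Lemma~\ref{smooth}(ii) grows with the number of particles and
with the momentum cutoff. In addition, the diagrams of section~4 are summed in absolute value. To reach fixed $\kappa$
by this method one would have to show that correlated graphs are small uniformly up to orders that grow like a power of
$\log L$. This remains open.

\section{APPENDIX: SMOOTHING ESTIMATES}

Here we prove Lemma~\ref{smooth}. Write $H_\pi=H^0+{\cal V}_\pi$, where $H^0$ is the kinetic energy.

{\it The commutator.} Let $0\le\lambda\le1$. Following Lavine~\cite{Lv}, put $m=\sum_{i<j}\langle x_i-x_j\rangle$ and
${\cal D}=\frac12(\nabla m\cdot p+p\cdot\nabla m)$. Then
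\[
i[H_\pi,{\cal D}]=p\cdot({\rm Hess}\,m)p-\tfrac14\Delta^2m-\nabla m\cdot\nabla{\cal V}_\pi .
\]
The first term is nonnegative by convexity. The second equals $15\sum_ew_e^2$, because
$\Delta^2\langle x\rangle=-15\langle x\rangle^{-7}$ in $\mathbb R^3$. The contribution of $V_{ij}$ to the third term is a
nonnegative multiple of
\[
\sum_l(x_i-x_j)\cdot\Bigl(\frac{x_i-x_l}{\langle x_i-x_l\rangle}-\frac{x_j-x_l}{\langle x_j-x_l\rangle}\Bigr),
\]
which is again nonnegative by convexity. Differentiating $\langle u,{\cal D}u\rangle$ along~(\ref{inh}) we obtain
\begin{equation}\label{mor}
\begin{split}
\sum_e\|w_eu\|^2_{L^2L^2}\le Ck^2\Bigl\{&\bigl(\sup\|u\|+\|j_0\|_{L^1L^2}\bigr)\sup\|\langle p\rangle u\|\\
&+\sum_e\|j_e\|_{L^2L^2}\bigl\|w_e(|u|+|\nabla u|)\bigr\|_{L^2L^2}\Bigr\}.
\end{split}
\end{equation}
Differentiating $\|u\|^2$ gives $\sup\|u\|^2\le2S\tn u$.

{\it Part {\rm(ii)}.} Split each partial derivative by a smooth cutoff at frequency $P$ in the corresponding variable.
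The low frequency part is a convolution, and it has norm at most $CP$ in the space weighted by $w_e$. So
$\|w_e\nabla u\|\le Ck(P\|w_eu\|+\delta)$, and the same holds without the weight. Now~(\ref{mor}) gives
\[
\tn u^2\le(CkP)^{C_0}\bigl((S+\delta)\tn u+S\sqrt L\,\delta\bigr),
\]
and (ii) follows.

{\it Part {\rm(iii)}.} Let $J=1+H^0/E$ and $0\le j\le K^2$. Translation of two momenta by $\pm q$ changes $J^j$ by a
factor at most $(1+|q|/\sqrt E)^{2K^2}$. This is at most $e^{|q|^\alpha}$ if $E$ is a large power of $\ell$.
By~(\ref{V}), $\|J^j{\cal V}_\pi J^{-j}\|\le Ck^2$. We can therefore replace the factors $J$ by $1+H_\pi/E$ one at a
time, with relative error $Ck^2/E$ at each step. If $E\ge K^5$, the norms $\|J^{K^2}u\|$ and
$\|(1+H_\pi/E)^{K^2}u\|$ agree up to a factor $2$. The second is conserved, and $\|J^{K^2}\varphi\|\le2\|\varphi\|$.
This gives (iii) with $P=\sqrt{2E}$.

{\it Part {\rm(i)}.} Put $R_\pi=(H_\pi-z)^{-1}$ and $R^0=(H^0-z)^{-1}$. It suffices to prove that for all pairs $e,e'$
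\begin{equation}\label{res}
\|w_eR_\pi w_{e'}\|\le C_k,\qquad{\rm Im}\,z>0,\quad0\le\lambda\le1 .
\end{equation}
Indeed, by Kato's theorem~\cite{Ka} this implies $\int\|w_ee^{-isH_\pi}\varphi\|^2ds\le C\|\varphi\|^2$, which controls
the source $j_0$. Plancherel's theorem in $s$ controls the sources $j_e$. A small complex change of $\lambda$ adds a
small source of the second kind, which can be absorbed.

We first recall the free estimate of Iorio and O'Carroll~\cite{IO}. If $e$ and $e'$ intersect, then
$\|w_ee^{-isH^0}w_{e'}\|\le C\langle s\rangle^{-3/2}$. If they are disjoint, the weights can be commuted to opposite sides
of a matrix element. The matrix element is then bounded by a product of two norms, each square integrable in $s$. In both
cases~(\ref{res}) holds for $R^0$.

Let $\vartheta_e$ be a smooth cutoff to the region where the relative momentum of $e$ exceeds a constant times $P$. Then
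\begin{equation}\label{fast}
\sup_z\|w_{e'}R^0\vartheta_ew_e\|\to0\qquad\hbox{as }P\to\infty .
\end{equation}
For disjoint pairs this follows as above from the local smoothing estimate
$\int\|w_e\vartheta_ee^{-isH^0}\varphi\|^2ds\le CP^{-1}\|\varphi\|^2$. For intersecting pairs the same estimate shows that
the Fourier transform of $w_{e'}e^{-isH^0}\vartheta_ew_e$ over all $s\in\mathbb R$ is $O(P^{-1/2})$. This remains true
after multiplication by a fixed function in $C_c^\infty(0,\infty)$. The remaining part of the half-line contributes
arbitrarily little, by the bound $C\langle s\rangle^{-3/2}$.

We now prove~(\ref{res}) by induction on $k$. Suppose that $\pi$ has several classes. If $e$ and $e'$ lie in one class,
diagonalize the Hamiltonians of the other classes and use the induction hypothesis. If they lie in two different classes,
use the argument for disjoint pairs. All other cases follow from
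$R_\pi=R^0-R^0{\cal V}_\pi R^0+R^0{\cal V}_\pi R_\pi{\cal V}_\pi R^0$.

It remains to treat $H_k$, from which we remove the center of mass. Let $u=(H_k-z)^{-1}w_{e'}j$ with $\|j\|=1$, and let
$X=\sum_e\|w_eu\|$. Suppose first that $z$ is bounded. Apply~(\ref{mor}) to $e^{-izs}u$ on $(-\infty,0]$. We have
\begin{gather*}
{\rm Im}\,z\,\|u\|^2\le X,\qquad{\rm Im}\,z\,\|u\|\le1,\\
\|\nabla u\|\le C(\|u\|+1),\qquad\|w_{e'}\nabla u\|\le C(X+1),
\end{gather*}
the last two by elliptic regularity. Hence $X^2\le C(X+1)$.

For large $z$ we use a partition of unity in momentum. Any $k$ momenta can be split into two groups whose distance is at
least $1/k$ times their diameter. So we can write $1=\psi_0+\sum_\pi\psi_\pi$ with smooth functions of $p/P$, where
$\pi$ runs over the partitions into two classes. Here $\psi_0$ has compact support, $\psi_\pi$ is homogeneous of degree
zero at infinity, and $\psi_\pi=\vartheta_e\psi_\pi$ for every pair $e$ between the classes of $\pi$. Then
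\[
(H_\pi-z)\psi_\pi u=\psi_\pi w_{e'}j+[{\cal V}_\pi,\psi_\pi]u-\lambda\sum_{e\ {\rm between\ classes}}
\vartheta_e\psi_\pi V_eu .
\]
The operators $w_e^{-1}\psi_\pi w_e$ are uniformly bounded, and $w_e^{-1}[V_e,\psi_\pi]w_e^{-1}=O(1/P)$. By the resolvent
identity,~(\ref{fast}) holds also for $R_\pi$. Therefore $\|w_e\psi_\pi u\|\le C+o(1)X$ as $P\to\infty$. Finally
$\|\psi_0u\|\le C(1+X)/|z|$ for $|z|\ge CP^2$. Choosing first $P$ and then $|z|$ large, we obtain $X\le C$. This
completes the proof. \hfill$\square$

\end{document}
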